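\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mdframed}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\Split}{\textsf{split}}
\newcommand{\Descend}{\textsf{descend}}
\newcommand{\tO}{\widetilde{O}}

\title{Reconstructing Bounded-Degree Graphs from $n^{5/4+o(1)}$ Distance Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A connected, unweighted graph on $n$ known vertices is hidden behind an oracle that returns the distance between any two of them. We study how many queries are needed to find its edges. For graphs of bounded degree, [Mathieu and Zhou '13] gave an algorithm with $\tO(n^{3/2})$ queries, and [Kannan, Mathieu and Zhou '18] asked whether an almost linear number is enough. To our knowledge, the exponent $3/2$ has not been improved since, even for graphs of logarithmic diameter.

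Our first result is a zero-error randomized algorithm that reconstructs every graph of maximum degree $n^{o(1)}$ with $n^{5/4+o(1)}$ queries in expectation.

Our second result is a deterministic algorithm with $D \cdot n^{1+o(1)}$ queries for such graphs of diameter $D$, which is almost optimal when $D = n^{o(1)}$. With randomization, the diameter can be replaced by one plus the Gromov hyperbolicity. Whether $n^{1+o(1)}$ queries suffice for all bounded-degree graphs remains open.

The algorithms use structures that resemble the low diameter small neighborhood decompositions that [Saha, Xu and Ye '26] used for multiple-source shortest paths. We compute finer and finer decompositions of the unknown graph, and each one serves as an adjacency oracle for a local search that finds the clusters of the next.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Most work on shortest paths starts from a graph and computes its distances. In several settings the task is reversed: distances can be measured, at a cost, and the graph is unknown. Examples include recovering an evolutionary tree from distances between species \cite{Hei89} and mapping a communication network by probing it \cite{BEE06}. The standard model for this task is the following.

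\begin{definition}[Reconstruction from Distance Queries]
Let $G=(V,E)$ be a connected, undirected, unweighted graph. Given $V$, an upper bound $\Delta$ on the maximum degree, and an oracle that returns $\dist(u,v)$ for any $u,v\in V$, output $E$. The cost of an algorithm is its number of oracle queries.
\end{definition}

Querying all pairs always works. Without a degree bound nothing much better is possible, since $\Omega(n^2)$ queries are needed to tell a star from a star with one extra edge \cite{RS07}. Research has therefore focused on bounded degree. Here Mathieu and Zhou \cite{MZ13} gave a randomized algorithm with $\tO(n^{3/2})$ queries,\footnote{$\tO$ hides polylogarithmic factors. Bounds quoted from earlier work are for constant $\Delta$.} while the known lower bound is $\Omega(n\log n)$ and holds already for trees \cite{BG23}.

Kannan, Mathieu and Zhou \cite{KMZ18} showed that $n^{1+o(1)}$ queries suffice for two easier problems: verifying a proposed graph, and reconstruction from an oracle that returns a whole shortest path. They left open whether the same is true for reconstruction from distances. Later work has given near-linear algorithms for special classes of graphs, but we know of no improvement to the exponent in general.

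\begin{question}
\label{q:main}
Can bounded-degree graphs be reconstructed with $n^{3/2-\Omega(1)}$ distance queries? Can they be reconstructed with $n^{1+o(1)}$?
\end{question}

We show that the answer to the first part is yes. We settle the second part for graphs of small diameter, and more generally of small hyperbolicity, but not for all graphs. All of our bounds carry an overhead of
\[
\Gamma := 2^{O\left(\sqrt{\log n\cdot\log(\Delta\log n)}\right)},
\]
which is $n^{o(1)}$ whenever $\Delta=n^{o(1)}$.

\subsection{Graphs of Arbitrary Diameter}

Our main theorem needs no assumption other than the degree bound.

\begin{theorem}
\label{thm:main}
There is a randomized algorithm that reconstructs any connected graph of maximum degree at most $\Delta$ with $n^{5/4}\cdot\Gamma$ distance queries in expectation. Its output is always correct.
\end{theorem}

The algorithm of \cite{MZ13} cuts the graph once, into about $\sqrt n$ overlapping cells of about $\sqrt n$ vertices, and queries all pairs in each cell. It is natural to try to cut the cells again. The obstacle is that the vertices which separate a cell well may lie outside it, and a search through all of $V$ for each cell is too expensive. We find these vertices by walking to them in the unknown graph.

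\subsection{Graphs of Small Diameter}

When the walks are short, the same approach uses an almost linear number of queries and needs no randomness.

\begin{theorem}
\label{thm:diameter}
There is a deterministic algorithm that reconstructs any connected graph of maximum degree at most $\Delta$ and diameter $D$ with $D\cdot n\cdot\Gamma$ distance queries.
\end{theorem}

For example, every bounded-degree expander can be reconstructed with $n^{1+o(1)}$ queries. A near-linear bound was known for random regular graphs \cite{MZ23}. For worst-case graphs of logarithmic diameter, we know of no earlier bound below $\tO(n^{3/2})$.

Our next theorem uses the \emph{low diameter small neighborhood decomposition} of Saha, Xu and Ye \cite{SXY26}. This is a partition of $V$ into clusters of small diameter whose neighborhoods have small total size. They use the two properties to speed up many breadth-first searches at once: the work done from a cluster stays inside its neighborhood, and each search meets the cluster in only a few layers. Since we cannot see the neighborhoods, we work with supersets of them.

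\begin{definition}
\label{def:outer}
For $d,\phi\ge1$, an \emph{outer $(d,\phi)$-decomposition} is a partition $V_1\sqcup\dots\sqcup V_p$ of $V$, together with sets $U_i\supseteq N(V_i)$, such that $\diam(U_i)\le d$ for all $i$ and $\sum_i|U_i|\le\phi n$.
\end{definition}

The sets $U_i$ may be very large, so such a decomposition can be far from revealing any particular edge. We show that it is nevertheless enough.

\begin{theorem}
\label{thm:reduction}
Given an outer $(d,\phi)$-decomposition of $G$, there is a deterministic algorithm that reconstructs $G$ with $d\phi^2\cdot n\cdot\Gamma$ distance queries.
\end{theorem}

Theorem~\ref{thm:diameter} is the case $V_1=U_1=V$. Conversely, once $G$ is known, the singletons and their neighborhoods form an outer $(2,\Delta+1)$-decomposition. The second part of Question~\ref{q:main} is thus equivalent to finding an outer $(n^{o(1)},n^{o(1)})$-decomposition with $n^{1+o(1)}$ queries.

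\paragraph{Hyperbolic Graphs.}
A graph is \emph{$\delta$-hyperbolic} if all vertices $u,v,x,y$ satisfy
\begin{equation}
\label{eq:hyperbolic}
\dist(u,v)+\dist(x,y)\le\max\{\dist(u,x)+\dist(v,y),\ \dist(u,y)+\dist(v,x)\}+2\delta .
\end{equation}
A graph of diameter $D$ is $D$-hyperbolic, and a graph of treelength $\tau$ is $O(\tau)$-hyperbolic \cite{CDE08}. Our last result therefore covers graphs of treelength $n^{o(1)}$, where near-linear algorithms were known for constant treelength \cite{BG24}.

\begin{theorem}
\label{thm:hyperbolic}
There is a randomized algorithm that reconstructs any connected $\delta$-hyperbolic graph of maximum degree at most $\Delta$ with $(\delta+1)\cdot n\cdot\Gamma$ distance queries in expectation. Its output is always correct, and it does not need to know $\delta$.
\end{theorem}

\subsection{Related Works}

Our algorithms draw on several lines of work.

\begin{enumerate}
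\item Reconstruction and verification: The closest work is \cite{MZ13,KMZ18}, which selects centers as in Thorup--Zwick routing \cite{TZ01} and forms extended Voronoi cells. Those papers bound the size of a cell by looking at the vertices within distance two of its center, and Lemma~\ref{lem:local} is a version of that argument. The verification algorithm of \cite{KMZ18} applies the construction recursively, with the same kind of overhead $\Gamma$, but it uses the proposed graph to choose its centers. What we add is a way to find centers at every level without knowing the graph.

\item Special graph classes: For bounded degree, near-linear reconstruction is known for trees \cite{Hei89}, outerplanar graphs \cite{MZ13}, chordal graphs \cite{KMZ18,RLYW21}, graphs without long induced cycles \cite{BG23}, graphs of bounded treelength \cite{BG24}, and random regular graphs \cite{MZ23}. Our spanning tree routine (Lemma~\ref{lem:tree}) follows a pattern used in that literature, where sampled shortest paths locate a balanced split.

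\item Decompositions: Carving out balls that have stopped expanding goes back to the sparse covers of Awerbuch and Peleg \cite{AP90}, and it also underlies \cite{SXY26}. To keep each vertex in few clusters we use iterative reweighting \cite{Wel88,Cla95}.

\item Local search: Starting a descent from the best of many random points is due to Aldous \cite{Ald83}. We adapt it to a graph whose edges are expensive to look up, using a standard partition of a tree into small subtrees \cite{Fre85}. For hyperbolic graphs we use the principle that the midpoint of a far pair is an approximate center \cite{CDE08}.
\end{enumerate}

\subsection{Open Questions}

Three problems seem natural.

\begin{enumerate}
\item Do $n^{1+o(1)}$ queries suffice for all bounded-degree graphs? We do not know the answer even for planar graphs.
\item Can the overhead $\Gamma$ be made polylogarithmic for constant $\Delta$ and logarithmic diameter?
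\item Can Theorem~\ref{thm:main} be derandomized?
\end{enumerate}

\paragraph{Outline.}
Section~\ref{sec:overview} describes the ideas informally, and Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:covers} reduces reconstruction to finding a single non-expanding ball. Section~\ref{sec:low} proves Theorems~\ref{thm:diameter} and~\ref{thm:reduction}. Section~\ref{sec:general} proves Theorems~\ref{thm:main} and~\ref{thm:hyperbolic}.

\section{Technical Overview}
\label{sec:overview}

In this section $\Delta$ is constant and we ignore $n^{o(1)}$ factors. We maintain a collection of clusters of size at most $k$ such that every edge lies inside some cluster. Initially $V$ is the only cluster. If the total size of the clusters is about $n$, then querying all pairs inside clusters costs $nk$. The goal is to make $k$ small.

\subsection{Warm-Up: Splitting One Cluster}

Let $U$ be a cluster, and query a vertex $w$ against all of $U$. An edge with one endpoint in the ball $N(w,h)$ has both endpoints in $N(w,h+1)$. So we may output $U\cap N(w,h+1)$ as a new cluster and delete $N(w,h)$ from $U$. This is useful if both sets contain about $\theta$ vertices of $U$, where $\theta$ is somewhat smaller than $k$.

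In \cite{SXY26}, a ball that does not expand is found by fixing its center and growing its radius. That does not work for us, because we count only vertices of $U$. For instance, if $U$ is the set of leaves of a complete binary tree and $w$ is the root, the ball goes from containing none of $U$ to all of it in one step.

We move the center instead. Let $f(v)$ be the least radius at which the ball around $v$ contains $\theta$ vertices of $U$. Suppose that no vertex within distance two of $w$ has a smaller value than $h=f(w)$. The ball $N(w,h+1)$ is covered by the balls of radius $h-1$ around those vertices, and each of these contains fewer than $\theta$ vertices of $U$. Hence it contains only $O(\theta)$ of them. It is therefore enough to find a \emph{local minimum} of $f$, which we do by descent.

\subsection{Splitting All Clusters Together}

A step of the descent needs the neighbors of the current vertex, which may be far from $U$. Finding them from scratch costs $n$ queries. There are about $n/k$ clusters, so even one step per cluster would cost $n^2/k$.

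The way out is to refine all clusters in rounds. At the start of a round, \emph{every} vertex has its neighbors confined to a few clusters of size $k$. A step of any descent then costs about $k$ queries, wherever in the graph it takes place. Now the diameter enters. A cluster of diameter $D$ meets at most $D+1$ breadth-first layers around one of its vertices, so $f$ starts at a value of at most $D$ and the descent has at most $D$ steps. A round costs $(n/k)\cdot D\cdot k=nD$, whatever the value of $k$.

Each round increases the overlap between clusters by a factor of $O(\log n)$. We therefore use few rounds and shrink $k$ by a large factor in each. Balancing the two gives the overhead $\Gamma$.

\subsection{Shortening the Descents}

When the diameter is large we need a better starting point. If $f$ is defined from a small random sample of $U$, then evaluating it takes $n^{o(1)}$ queries, while looking up neighbors still takes $k$. After starting from the best of $n/\rho$ random vertices, we expect at most $\rho$ steps. A round then costs $n^2/(k\rho)+n\rho$. Stopping at $k=\rho=n^{1/3}$ already gives $n^{4/3}$ queries.

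To do better, we first learn a spanning tree, which takes only $\tO(n)$ queries, and cut it into pieces of about $\rho$ vertices. We start from the best of $n/\rho^2$ random pieces, so that only about $\rho$ pieces are better. At each step we also evaluate $f$ on the whole current piece. Since $f$ changes by at most one along an edge, after $\rho$ steps the descent is confined to the better pieces, and it visits each of them at most twice. The cost of a round becomes
\[
\frac nk\left(\frac{n}{\rho^2}+\rho^2+\rho k\right),
\]
and stopping at $k=\rho=n^{1/4}$ gives $n^{5/4}$.

\section{Preliminaries}
\label{sec:prelims}

We assume $n\ge2$ and $\Delta\ge2$. We write $\log$ for $\log_2$ and $\ln$ for the natural logarithm. All distances are measured in $G$. The ball of radius $r$ around $v$ is $N(v,r)=\{u:\dist(v,u)\le r\}$, which is empty for $r<0$. We put $N(v)=N(v,1)$ and $N(S)=\bigcup_{v\in S}N(v)$. The diameter of a set is $\diam(S)=\max_{u,v\in S}\dist(u,v)$. By the degree bound, $|N(v,2)|\le\Delta^2+1$.

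To \emph{query $v$ against $S$} is to ask for $\dist(v,u)$ for all $u\in S$. For weights $\wt$ on a set $X$ and for $S\subseteq V$, we write $\wt(S)$ for the total weight of $S\cap X$.

Three parameters are fixed throughout:
\[
\Lambda=4(\Delta^2+1),\qquad \lambda=4\Lambda\ln n+1,\qquad \Psi=2^{\sqrt{\log n\cdot\log\lambda}} .
\]
Any factor $\Psi^{O(1)}$ has the form $\Gamma$. If $\lambda>n$ then $\Psi>n$, and querying all pairs proves all of our theorems. So we assume $\lambda\le n$. Then $\lambda\le\Psi$, and each of $\Delta$, $\Lambda$ and $\log n$ is $O(\Psi)$.

We use the Chernoff bounds in the following form. If $Y$ is a sum of independent $\{0,1\}$ variables, then $\Pr[Y\ge2t]\le e^{-t/3}$ for any $t\ge\mathbb{E}[Y]$, and $\Pr[Y\le\mathbb{E}[Y]/2]\le e^{-\mathbb{E}[Y]/8}$.

\section{Small Neighborhood Covers}
\label{sec:covers}

We first define the structure that all of our algorithms maintain.

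\begin{definition}
\label{def:cover}
A \emph{$(k,\mu)$-cover} is a collection $\calC$ of subsets of $V$, called clusters, together with a list $\calC(v)\subseteq\calC$ for each vertex $v$, such that:
\begin{enumerate}
\item (Cluster Size) $|U|\le k$ for all $U\in\calC$.
\item (Total Size) $\sum_{U\in\calC}|U|\le\mu n$.
\item (Neighborhoods) For all $v$ we have $|\calC(v)|\le\mu$, and every edge incident to $v$ has both endpoints in some cluster of $\calC(v)$.
\end{enumerate}
\end{definition}

Given a $(k,\mu)$-cover, we can find $N(v)$ for any $v$ with at most $\mu k$ queries, by querying $v$ against the clusters in $\calC(v)$. We call this a \emph{lookup}. Finding $N(v,2)$ takes at most $\Delta+1$ lookups.

To refine a cover, we repeatedly solve the following problem.

\begin{definition}
\label{def:instance}
An \emph{instance} is a triple $(X,\wt,\theta)$, where $X\subseteq V$, every $x\in X$ has a weight $1\le\wt(x)<\theta$, and $\wt(X)\ge2\theta$. It has \emph{scale $k$} if $\wt(X)\le k$ and $\theta=k/(\Lambda\Psi)$. A \emph{good ball} for the instance is a pair $(w,h)$, with $w\in V$ and $h$ a nonnegative integer, such that
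\[
\wt(N(w,h))\ge\theta\qquad\text{and}\qquad\wt(N(w,h+1))\le\Lambda\theta .
\]
\end{definition}

The center $w$ need not belong to $X$. At scale $k$ we have $|X|\le k$, so $k$ queries suffice to test whether a pair is a good ball.

\subsection{Splitting a Cluster}

The next procedure carves good balls out of a cluster. It raises the weight of a vertex each time that vertex is output without being deleted, which prevents any vertex from being output too often.

\begin{mdframed}
$\Split(U,\theta)$:
\begin{enumerate}
\item Let $X\gets U$, and let $\wt(x)\gets1$ for all $x\in X$.
\item While $\wt(X)\ge2\theta$:
\begin{enumerate}
\item If some vertex of $X$ has weight at least $\theta$, let $w$ be a heaviest vertex of $X$ and let $h\gets0$. Otherwise, let $(w,h)$ be a good ball for $(X,\wt,\theta)$.
\item Query $w$ against $X$. Let $K\gets X\cap N(w,h)$ and $F\gets(X\cap N(w,h+1))\setminus K$.
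\item Output the cluster $K\cup F$.
\item Delete $K$ from $X$. Multiply the weight of each vertex of $F$ by $1+\frac{1}{2\Lambda}$.
\end{enumerate}
\item Output the cluster $X$.
\end{enumerate}
\end{mdframed}

\begin{lemma}
\label{lem:split}
Let $\theta\ge1$. Then $\Split(U,\theta)$ performs at most $2|U|/\theta$ iterations, and $\wt(X)\le|U|$ at all times. Moreover:
\begin{enumerate}
\item Every output cluster has at most $\Lambda\theta$ vertices.
\item Every vertex of $U$ lies in at most $\lambda$ output clusters.
\item Every edge with both endpoints in $U$ has both endpoints in some output cluster.
\end{enumerate}
\end{lemma}

\begin{proof}
In every iteration, $\wt(K)\ge\theta$ and $\wt(F)\le\Lambda\cdot\wt(K)$. For a good ball this is the definition. In the other case, $K=\{w\}$, and $F$ consists of at most $\Delta$ vertices, none heavier than $w$. Hence Step 2(d) lowers $\wt(X)$ by
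\[
\wt(K)-\frac{\wt(F)}{2\Lambda}\ \ge\ \frac{\wt(K)}{2}\ \ge\ \frac\theta2 .
\]
Since $\wt(X)$ starts at $|U|$, the first two assertions follow.

All weights are at least $1$. A cluster from a good ball therefore has at most $\Lambda\theta$ vertices, and the last cluster has fewer than $2\theta$. Any other cluster has at most $\Delta+1\le\Lambda\theta$ vertices. This proves item 1.

If a vertex belongs to $F$ in $j$ iterations, then after the last of them it is still in $X$ and has weight $(1+\frac1{2\Lambda})^j\le|U|\le n$. Since $\ln(1+y)\ge y/2$ for $0\le y\le1$, we get $j\le4\Lambda\ln n$. The vertex is output once more, either in a set $K$ or in Step 3. This proves item 2.

For item 3, let $uv$ be an edge inside $U$. If neither endpoint is ever deleted, both are output in Step 3. Otherwise, consider the first iteration that deletes one of them, say $u\in K$. At the start of this iteration $v\in X$, and $\dist(w,v)\le h+1$. So $v\in K\cup F$.
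\end{proof}

\subsection{From Good Balls to Reconstruction}

We now apply $\Split$ to all clusters in rounds. The search for a good ball is allowed to use the cover from the start of the round.

\begin{theorem}
\label{thm:refine}
Let $\calC_0$ be a given $(n,\phi)$-cover, and let $\Lambda\le\kappa\le n$. Suppose that for every $k\in[\kappa,n]$ there is a procedure with the following guarantee. Given a $(k,\phi\Psi)$-cover and an instance of scale $k$ whose set $X$ lies inside a cluster of $\calC_0$, it returns a good ball using at most $Q(k)$ queries in expectation. Then $G$ can be reconstructed, without error, using
\[
\phi n\cdot\Psi^{O(1)}\cdot\left(\kappa+\max_{\kappa\le k\le n}\frac{Q(k)}{k}\right)
\]
queries in expectation. If the procedures are deterministic, so is the algorithm.
\end{theorem}

\begin{proof}
The algorithm is as follows.

\begin{mdframed}
\textbf{Input:} An $(n,\phi)$-cover $\calC_0$ and a threshold $\kappa$.
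\begin{enumerate}
\item Let $\calC\gets\calC_0$ and $k\gets n$.
\item While $k/\Psi\ge\kappa$:
\begin{enumerate}
\item Let $\theta\gets k/(\Lambda\Psi)$. Run $\Split(U,\theta)$ for every $U\in\calC$, using $\calC$ to find good balls.
\item Let $\calC'$ be the collection of all output clusters. For each $v$, let $\calC'(v)$ consist of those that contain $v$ and came from a cluster of $\calC(v)$.
\item Let $\calC\gets\calC'$ and $k\gets k/\Psi$.
\end{enumerate}
\item Look up $N(v)$ for every $v\in V$.
\end{enumerate}
\textbf{Output:} The edges found in Step 3.
\end{mdframed}

\paragraph{Correctness.}
We claim that after $i$ rounds, $\calC$ is a $(k,\phi\lambda^i)$-cover and each of its clusters lies inside a cluster of $\calC_0$. This holds for $i=0$. In any round, $\theta\ge\kappa/\Lambda\ge1$, so Lemma~\ref{lem:split} applies. By item 1, the new clusters have size at most $\Lambda\theta=k/\Psi$. By item 2, the total size and the length of each list grow by a factor of at most $\lambda$. By item 3, each edge incident to $v$ lies inside a cluster of $\calC'(v)$. The new clusters are subsets of the old ones, so the claim follows.

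The number $\ell$ of rounds satisfies $\Psi^\ell\le n$. Therefore
\[
\lambda^\ell\le2^{\log\lambda\cdot\log n/\log\Psi}=\Psi ,
\]
and $\calC$ is always a $(k,\phi\Psi)$-cover. Every instance that arises has $\wt(X)\le|U|\le k$, and so has scale $k$. Thus the assumed procedure can be called whenever it is needed, and the lookups in Step 3 return exactly $E$.

\paragraph{Query Complexity.}
By Lemma~\ref{lem:split}, the number of iterations of $\Split$ in one round is at most
\[
\sum_{U\in\calC}\frac{2|U|}{\theta}\le\frac{2\phi\Psi n}{\theta}=2\Lambda\Psi^2\cdot\frac{\phi n}{k}.
\]
Conditioned on the past, each costs at most $Q(k)+k$ queries in expectation. There are at most $\log n$ rounds. In Step 3 we have $k<\Psi\kappa$, so the $n$ lookups cost at most $n\cdot\phi\Psi\cdot\Psi\kappa$ queries. Adding these up gives the stated bound.
\end{proof}

\section{Reconstruction from a Low Diameter Decomposition}
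\label{sec:low}

It remains to find good balls. We obtain them from local minima of a function that measures how far a vertex must look to see weight about $\theta$.

\begin{definition}
A \emph{radius function} for an instance $(X,\wt,\theta)$ is a map $f:V\to\mathbb{Z}_{\ge0}$ such that every $v\in V$ satisfies
\[
\wt(N(v,f(v)))\ge\theta\qquad\text{and}\qquad\wt(N(v,f(v)-1))\le4\theta .
\]
A vertex $w$ is a \emph{local minimum} of a map $f$ on $V$ if $f(b)\ge f(w)$ for all $b\in N(w,2)$.
\end{definition}

\begin{lemma}
\label{lem:local}
If $w$ is a local minimum of a radius function $f$, then $(w,f(w))$ is a good ball.
\end{lemma}

\begin{proof}
Let $h=f(w)$. We have $\wt(N(w,h))\ge\theta$, and every single vertex weighs less than $\theta$, so $h\ge1$. We claim that
\[
N(w,h+1)\subseteq\bigcup_{b\in N(w,2)}N(b,h-1).
\]
Indeed, let $x\in N(w,h+1)$. If $\dist(w,x)\le2$, take $b=x$. Otherwise, take $b$ to be the vertex at distance two from $w$ on a shortest path to $x$.

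For each $b\in N(w,2)$ we have $h\le f(b)$, and hence $\wt(N(b,h-1))\le4\theta$. There are at most $\Delta^2+1$ such vertices $b$, so $\wt(N(w,h+1))\le\Lambda\theta$.
\end{proof}

A local minimum can be found from any starting vertex by the obvious method.

\begin{mdframed}
$\Descend(f,w)$:
\begin{enumerate}
\item Find $N(w,2)$ by lookups, and evaluate $f$ on it.
\item If $w$ is a local minimum, return $w$. Otherwise, replace $w$ by a vertex of $N(w,2)$ with the smallest value and go to Step 1.
\end{enumerate}
\end{mdframed}

Each iteration uses at most $\Delta+1$ lookups and $\Delta^2+1$ evaluations. Every move lowers the integer $f(w)$, so a descent from $w$ has at most $f(w)-\min_v f(v)+1$ iterations.

\begin{proof}[Proof of Theorems~\ref{thm:diameter} and~\ref{thm:reduction}]
Let $\calC_0$ consist of the sets $U_i$ of the given decomposition, with $\calC_0(v)=\{U_i\}$ for $v\in V_i$. This is an $(n,\phi)$-cover.

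Consider an instance of scale $k$ with $X$ inside some $U_i$, and suppose that we have a $(k,\phi\Psi)$-cover. Let $f(v)$ be the least $h\ge0$ with $\wt(N(v,h))\ge\theta$. This is a radius function, and it can be evaluated at $v$ by querying $v$ against $X$, at a cost of at most $k$. Any $w\in X$ has $X\subseteq N(w,d)$, and thus $f(w)\le d$. So $\Descend(f,w)$ stops within $d+1$ iterations, and by Lemma~\ref{lem:local} it yields a good ball. Its cost is at most
\[
Q(k)=(d+1)\bigl((\Delta+1)\cdot\phi\Psi k+(\Delta^2+1)\cdot k\bigr)\le d\phi k\cdot\Psi^{O(1)} .
\]
Theorem~\ref{thm:refine} with $\kappa=\Lambda$ now gives a deterministic algorithm with $d\phi^2n\cdot\Psi^{O(1)}$ queries. This proves Theorem~\ref{thm:reduction}. Taking $V_1=U_1=V$, $d=D$ and $\phi=1$ proves Theorem~\ref{thm:diameter}.
\end{proof}

\section{Reconstruction of General Graphs}
\label{sec:general}

For graphs of large diameter we need two more tools: a spanning tree of $G$, and a radius function that is cheap to evaluate. Throughout this section we apply Theorem~\ref{thm:refine} with $\calC_0=\{V\}$ and $\phi=1$, so a lookup at scale $k$ costs at most $\Psi k$ queries.

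\subsection{Learning a Shortest Path Tree}

\begin{lemma}
\label{lem:tree}
For any root $a\in V$, a shortest path tree of $G$ rooted at $a$ can be found, without error, using $O(\Delta^2n\log^2n)$ queries in expectation.
\end{lemma}

\begin{proof}
Call a pair $(a,U)$ \emph{closed} if $a\in U$ and every shortest path from $a$ to a vertex of $U$ lies in $U$. The pair $(a,V)$ is closed. Given a closed pair, we recursively find a tree on $U$ that contains a shortest path of $G$ from $a$ to each vertex of $U$. For $w\in U$, define the \emph{shadow}
\[
S(w)=\{v\in U:\dist(a,w)+\dist(w,v)=\dist(a,v)\}.
\]

\begin{claim}
\label{clm:closed}
If $(a,U)$ is closed and $w\in U\setminus\{a\}$, then $(w,S(w))$ and $(a,U\setminus S(w))$ are closed. Also, $w$ has a neighbor $y\in U\setminus S(w)$ with $\dist(a,y)=\dist(a,w)-1$.
\end{claim}

\begin{proof}
Let $v\in S(w)$, and let $x$ lie on a shortest path from $w$ to $v$. Prepending a shortest path from $a$ to $w$ gives a shortest path from $a$ to $v$ that visits $w$ and then $x$. Hence $x\in U$ and $x\in S(w)$.

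Next, let $v\in U\setminus S(w)$, and let $x$ lie on a shortest path from $a$ to $v$. Then $x\in U$. If $x\in S(w)$, then some shortest path from $a$ to $x$ passes through $w$. It extends to a shortest path from $a$ to $v$, which contradicts $v\notin S(w)$.

Finally, every vertex of $S(w)$ is at least as far from $a$ as $w$ is. So $a\notin S(w)$, and we may take $y$ to be the predecessor of $w$ on a shortest path from $a$.
\end{proof}

\begin{claim}
\label{clm:balanced}
If $(a,U)$ is closed and $|U|\ge2$, then some $w\in U$ has $\frac{|U|}{3\Delta}\le|S(w)|\le\frac{|U|}{2}$.
\end{claim}

\begin{proof}
Among the vertices $p\in U$ with $|S(p)|>|U|/2$, choose one farthest from $a$. Such vertices exist since $S(a)=U$. For $v\in S(p)\setminus\{p\}$, let $b$ be the successor of $p$ on a shortest path from $p$ to $v$. Then $b\in U$, the vertex $b$ is farther from $a$ than $p$, and $v\in S(b)$. Thus at most $\Delta$ shadows, each of size at most $|U|/2$, cover $S(p)\setminus\{p\}$. This set has at least $\lfloor|U|/2\rfloor\ge|U|/3$ vertices, so one of these shadows is large enough.
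\end{proof}

There is nothing to do if $|U|=1$. Otherwise we proceed as follows, where $C$ is a sufficiently large constant.

\begin{mdframed}
\textbf{Input:} A closed pair $(a,U)$ with $|U|\ge2$.
\begin{enumerate}
\item Draw $\lceil C\Delta\ln n\rceil$ independent uniform samples from $U$. Query $a$ and each sample against $U$. This determines, for every $w\in U$, the fraction of samples that lie in $S(w)$.
\item Choose a vertex $w$ whose fraction is in $[\frac1{4\Delta},\frac23]$, and query it against $U$. If there is no such vertex, or if $|S(w)|/|U|\notin[\frac1{8\Delta},\frac34]$, go back to Step 1.
\item Recurse on $(w,S(w))$ and $(a,U\setminus S(w))$. Join the two trees by an edge $yw$ as in Claim~\ref{clm:closed}.
\end{enumerate}
\end{mdframed}

The vertex $w$ in Step 3 is not $a$, because $S(w)\ne U$. The distances from $a$ and from $w$ identify a suitable $y$. By Claim~\ref{clm:closed} and induction, the resulting tree has the required shortest paths.

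By the standard Chernoff bounds and a union bound over $U$, the following holds with probability at least $1/2$. The vertex from Claim~\ref{clm:balanced} has its sampled fraction in $[\frac1{4\Delta},\frac23]$, and every vertex with its sampled fraction in that interval has its true fraction in $[\frac1{8\Delta},\frac34]$. So each attempt reaches Step 3 with probability at least $1/2$, and a call costs $O(|U|\Delta\log n)$ queries in expectation, excluding the recursion. Both parts have at most $(1-\frac1{8\Delta})|U|$ vertices, so the recursion has depth $O(\Delta\log n)$. The sets at any one depth are disjoint, which gives the bound.
\end{proof}

\subsection{A Sampled Radius Function}

Fix an instance $(X,\wt,\theta)$ of scale $k$, and set
\[
z=\left\lceil\frac{12\,\wt(X)\ln n}{\theta}\right\rceil,\qquad m=\frac{2\theta z}{\wt(X)} .
\]
Since $2\theta\le\wt(X)\le\Lambda\Psi\theta$, we have $24\ln n\le m\le z\le\Psi^{O(1)}$. Draw $z$ independent samples from $X$, each with probability proportional to weight. Define the \emph{sampled function}
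\[
f(v)=\min\{h\ge0:N(v,h)\text{ contains at least $m$ samples, counted with multiplicity}\}.
\]
It can be evaluated with $z$ queries. Since $N(v,h)\subseteq N(u,h+\dist(u,v))$, for every outcome of the sample we have
\begin{equation}
\label{eq:lipschitz}
f(u)\le f(v)+\dist(u,v)\qquad\text{for all }u,v\in V.
\end{equation}

\begin{lemma}
\label{lem:sampled}
Suppose that, for every outcome of the sample, a local minimum of the sampled function and its value can be found with at most $q$ queries in expectation. Then a good ball can be found with at most $2(q+k)$ queries in expectation.
\end{lemma}

\begin{proof}
A ball of weight less than $\theta$ contains fewer than $m/2$ samples in expectation. It contains $m$ or more with probability at most $e^{-m/6}\le n^{-4}$. A ball of weight more than $4\theta$ contains more than $2m$ samples in expectation. It contains fewer than $m$ with probability at most $e^{-m/4}\le n^{-4}$. There are at most $n^2$ distinct nonempty balls, so with probability at least $1/2$ none of these events occurs. In that case $f$ is a radius function.

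We find a local minimum $w$ of $f$, and test with at most $k$ queries whether $(w,f(w))$ is a good ball. If it is not, we start again with a fresh sample. By Lemma~\ref{lem:local}, each attempt succeeds with probability at least $1/2$.
\end{proof}

\subsection{Local Search with Few Lookups}

Let $\rho=\lceil n^{1/4}\rceil$. We cut the tree from Lemma~\ref{lem:tree} into \emph{pieces}, which takes no queries. While the remaining tree has at least $\rho$ vertices, take a deepest vertex whose subtree has at least $\rho$ vertices. Remove that subtree as a piece, and call its top vertex its \emph{leader}. Any vertices left at the end form one more piece, whose leader is the root.

Below a leader, each child has a subtree of fewer than $\rho$ vertices. So every piece has at most $\Delta\rho$ vertices, all within distance $\rho-1$ of its leader. The number of pieces is $P\le n/\rho+1$.

\begin{lemma}
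\label{lem:search}
Given the pieces, a local minimum of any $f:V\to\mathbb{Z}_{\ge0}$ that satisfies \eqref{eq:lipschitz} can be found using $O(\Delta\rho)$ lookups and $O(\Delta^2\sqrt n)$ evaluations of $f$ in expectation.
\end{lemma}

\begin{proof}
We modify $\Descend$ in two ways.

\begin{mdframed}
\begin{enumerate}
\item Draw $t=\lceil P/\rho\rceil$ leaders independently and uniformly, and evaluate $f$ on them. Let $w$ be one with the smallest value.
\item Repeat:
\begin{enumerate}
\item Let $A$ be the union of $N(w,2)$ and the piece that contains $w$. Evaluate $f$ on $A$.
\item If no vertex of $A$ has a smaller value than $w$, return $w$. Otherwise, replace $w$ by a vertex of $A$ with the smallest value.
\end{enumerate}
\end{enumerate}
\end{mdframed}

\paragraph{Correctness.}
Every move lowers $f(w)$, so the loop stops. The returned vertex is a local minimum because $N(w,2)\subseteq A$.

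\paragraph{Number of Iterations.}
Let $h_0$ be the value found in Step 1. Call a piece \emph{better} if its leader has value less than $h_0$. Sort the leaders by value, breaking ties in a fixed way. There can be $i$ or more better pieces only if none of the first $i$ leaders was drawn. The expected number of better pieces is therefore at most
\[
\sum_{i=1}^{P}\left(1-\frac iP\right)^t\le P\int_0^1(1-y)^t\,dy=\frac{P}{t+1}\le\rho .
\]

After $\rho$ moves we have $f(w)\le h_0-\rho$. By \eqref{eq:lipschitz}, the leader of the piece that contains $w$ then has value at most $h_0-1$. So every iteration after the first $\rho$ starts in a better piece.

Also, at most two iterations start in any one piece $\Pi$. Suppose that iteration $j$ is the first of them. Iteration $j+1$, if there is one, starts at a value of at most $\min_{v\in\Pi}f(v)$. All later iterations start at strictly smaller values, and hence outside $\Pi$.

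The expected number of iterations is thus at most $3\rho$. Each uses at most $\Delta+1$ lookups and $\Delta\rho+\Delta^2+1$ evaluations. Step 1 uses $t\le n/\rho^2+2$ evaluations. The bounds follow from $\rho=\Theta(n^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We compute the tree and its pieces once, at an expected cost of $n\cdot\Psi^{O(1)}$ queries. At scale $k$, a lookup costs at most $\Psi k$ queries and an evaluation of the sampled function costs $\Psi^{O(1)}$. By Lemmas~\ref{lem:sampled} and~\ref{lem:search}, a good ball can be found with
\[
Q(k)\le\Psi^{O(1)}\cdot\left(\rho k+\sqrt n\right)
\]
queries in expectation. Apply Theorem~\ref{thm:refine} with $\kappa=\max\{\Lambda,\rho\}$. For $k\ge\kappa$ we have $\sqrt n/k\le\rho$, and so $Q(k)/k\le\Psi^{O(1)}\rho$. The expected total is $n\rho\cdot\Psi^{O(1)}=n^{5/4}\cdot\Psi^{O(1)}$, and the output is always correct.
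\end{proof}

\subsection{Extension to Hyperbolic Graphs}

In a hyperbolic graph, the shortest path tree already contains a good starting point for the descent. Let $a$ be the root of the tree. For vertices $x$ and $y$, let $c(x,y)$ be the ancestor of $x$ at distance $\min\{\lceil\dist(x,y)/2\rceil,\dist(a,x)\}$ from $x$.

\begin{lemma}
\label{lem:start}
If $G$ is $\delta$-hyperbolic and $f$ is the sampled function, then there are samples $x$ and $y$ with $f(c(x,y))\le\min_vf(v)+2\delta$.
\end{lemma}

\begin{proof}
Let $w^*$ minimize $f$, let $h=f(w^*)$, and let $Y$ be the multiset of samples in $N(w^*,h)$. It has at least $m$ elements. Let $x\in Y$ be farthest from $a$, and let $y\in Y$ be farthest from $x$. Put $r=\lceil\dist(x,y)/2\rceil$ and $c=c(x,y)$. Since $\dist(x,y)\le2h$, we have $r\le h$. It suffices to show that every $u\in Y$ has $\dist(c,u)\le r+2\delta$.

If $\dist(a,x)\le r$, then $c=a$ and $\dist(c,u)\le\dist(a,x)\le r$. Otherwise, $\dist(c,x)=r$ and $\dist(c,a)=\dist(a,x)-r$. By the choice of $x$ and $y$, we have $\dist(u,a)\le\dist(a,x)$ and $\dist(u,x)\le2r$. Now \eqref{eq:hyperbolic} gives
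\begin{align*}
\dist(c,u)+\dist(a,x)&\le\max\{\dist(c,a)+\dist(u,x),\ \dist(c,x)+\dist(u,a)\}+2\delta\\
&\le\dist(a,x)+r+2\delta . \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
We compute a shortest path tree once, by Lemma~\ref{lem:tree}. To find a local minimum of the sampled function, we query all pairs of samples, which determines the at most $z^2$ vertices $c(x,y)$. We evaluate $f$ at each of them and run $\Descend$ from the best. Choosing this starting point costs $O(z^3)\le\Psi^{O(1)}$ queries, and by Lemma~\ref{lem:start} the descent has at most $2\delta+1$ iterations. Lemma~\ref{lem:sampled} then gives $Q(k)\le(\delta+1)k\cdot\Psi^{O(1)}$. Theorem~\ref{thm:refine} with $\kappa=\Lambda$ bounds the expected total by $(\delta+1)n\cdot\Psi^{O(1)}$. The value of $\delta$ is used only in the analysis.
\end{proof}

\end{document}
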